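\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rs}{\rightsquigarrow}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bu}{\mathbf{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
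\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Topological mixing in singular directions]{Topological mixing of diagonal flows in singular directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a Zariski dense discrete subgroup of a semisimple real Lie group $G$ without compact factors. A regular diagonal flow is known to be topologically mixing on the components of its non-wandering set in $\G\backslash G$ exactly when its direction is interior to the limit cone. We give a necessary and sufficient condition for every diagonal flow, singular directions included, with no further assumption on $G$ or $\G$. A dense orbit always implies topological mixing of all orders. On a face of the Weyl chamber the limit cone does not decide the question, and the missing condition is a density property of loxodromic elements which depends only on the face. For a wall of $\SL(d,\R)$, it holds if and only if $\G$ contains an element with an irrational rotation at the corresponding place of its spectrum.
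\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected semisimple real linear Lie group with no compact factor, and $\G<G$ is discrete and Zariski dense. Fix a maximal split torus $A=\exp\fa$, a closed Weyl chamber $\fa^+$ with interior $\fa^{++}$, and a maximal compact subgroup $K$ with $G=K\exp(\fa^+)K$. Put $M=Z_K(A)$. Every $\theta\in\fa$ defines a flow $\phi_\theta^t(\G g)=\G ge^{t\theta}$ on $\G\backslash G$. Our aim is to find all the $\theta$ for which this flow is topologically mixing.

\subsection{Previous results}
For an irreducible lattice, every $\theta\neq0$ gives a mixing flow by the Howe--Moore theorem \cite{HM}. In rank one and infinite covolume, mixing of frame flows was studied by Winter \cite{Win} and by Maucourant--Schapira \cite{MS}.

In higher rank, Dang--Glorieux \cite{DG} showed that for $\theta\in\fa^{++}$ the Weyl chamber flow is topologically mixing on its non-wandering set in $\G\backslash G/M$ if and only if $\theta$ is interior to the limit cone. Dang \cite{Dang} lifted this to $\G\backslash G$ when the identity component of $M$ is abelian. Chow--Sarkar \cite[\S8]{CS} removed that assumption, as an application of their local mixing theorem for Anosov subgroups. The regular case is therefore settled.

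When $\theta$ is singular, its centralizer is no longer compact modulo $A$. For transverse and Anosov subgroups there are ergodicity and mixing theorems for the flow obtained after dividing by the semisimple part of this centralizer, see Kim--Oh--Wang \cite{KOW} and Edwards--Lee--Oh \cite{ELO}. They do not describe the motion along the non-compact group which has been divided out. We know of no earlier criterion for singular flows on $\G\backslash G$ itself in infinite covolume.

\subsection{Main setting}
Let $N$ and $N^-$ be the positive and negative maximal unipotent subgroups. Let $\eta_0$ and $\check\eta_0$ be the points of $\cF=G/MAN$ fixed by $MAN$ and $MAN^-$. We write $\Lambda\subset\cF$ for the limit set of $\G$ and $\Lambda^{(2)}$ for the set of transverse pairs in $\Lambda\times\Lambda$. Set
$$\tO_G=\{g\in G \mid (g\eta_0,g\check\eta_0)\in\Lambda^{(2)}\},\qquad \Omega_G=\G\backslash\tO_G .$$
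In \cite{Dang}, $\Omega_G$ is partitioned into finitely many closed $A$-invariant sets $\Omega_{[m]}$, which $M$ permutes transitively. We recall them in \S2.2, fix one of them, and call it $\Omega_0$.

Let $\lambda$ and $\mu$ be the Jordan and Cartan projections. The limit cone $\cC(\G)$ is the closure of $\R_+\lambda(\G)$. An element $\g$ is loxodromic if $\lambda(\g)\in\fa^{++}$, and then $\g^+,\g^-\in\cF$ denote its attracting and repelling points. Let $\Pi$ be the set of simple roots. For $J\subset\Pi$ put $\fa_J=\bigcap_{\alpha\in J}\ker\alpha$, and let $\cF\to G/P_J$ be the projection to the corresponding partial flag manifold (so $G/P_\emptyset=\cF$).

\begin{defin}\label{def-perm}
A subset $J\subset\Pi$ is \emph{permeable} for $\G$ if, for some $R>0$, the set
$$\{(\g^+,\g^-)\mid \g\in\G\text{ loxodromic},\ \alpha(\lambda(\g))\le R\text{ for all }\alpha\in J\}$$
is dense in $\Lambda^{(2)}$.
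\end{defin}

The empty set is always permeable, by a theorem of Benoist \cite{Ben}.

\subsection{Main result}
A flow is \emph{topologically mixing of all orders} if for all non-empty open sets $V_0,\dots,V_r$ there is $T$ such that, whenever $t_1,\dots,t_r\ge T$, some point of $V_0$ visits each $V_i$ at time $t_1+\dots+t_i$. The case $r=1$ is topological mixing.

\begin{theorem}\label{thm-main}
Let $\theta\in\fa^+$ and $J=\{\alpha\in\Pi\mid\alpha(\theta)=0\}$. The following are equivalent.
\begin{itemize}
\item[(a)] $(\Omega_0,\phi^t_\theta)$ has a dense orbit.
\item[(b)] $(\Omega_0,\phi^t_\theta)$ is topologically mixing.
\item[(c)] $(\Omega_0,\phi^t_\theta)$ is topologically mixing of all orders.
\item[(d)] $J$ is permeable and $\cC(\G)$ contains a neighbourhood of $\theta$ in $\fa_J$.
\item[(e)] $J$ is permeable and $\cC(\G)$ contains a neighbourhood of $\theta$ in $\fa^+$.
\end{itemize}
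For arbitrary $\theta\in\fa$, write $\theta=\Ad(\omega)\theta^+$ with $\omega\in N_K(A)$ and $\theta^+\in\fa^+$. Then (a), (b) and (c) are still equivalent. They hold if and only if $\tO_G\,\omega=\tO_G$ and $\theta^+$ satisfies (d).

Finally, if $J$ is permeable, then (d) holds for a non-empty open set of directions in $\fa_J$, and $\Lambda$ is a union of fibres of $\cF\to G/P_J$.
\end{theorem}

For $J=\emptyset$, the equivalence of (b) and (d) is the theorem of Dang and Chow--Sarkar, which we reprove along the way. Permeability cannot be dropped: in Example \ref{ex-neg} the limit cone is the whole chamber and a singular flow has no dense orbit.

For the walls of $\SL(d,\R)$, permeability is decided by a single element. Let $\alpha_i(v)=v_i-v_{i+1}$, and order the eigenvalues $\zeta_1,\dots,\zeta_d$ of a matrix by non-increasing modulus.

\begin{theorem}\label{thm-sl}
Let $G=\SL(d,\R)$ with $d\ge3$, and let $1\le i<d$. Then $\{\alpha_i\}$ is permeable if and only if $\G$ contains an element such that
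\begin{equation}\label{eq-type}
\zeta_{i+1}=\overline{\zeta_i}\notin\R,\qquad |\zeta_j|>|\zeta_{j+1}|\ \text{ for all }j\ne i,
\end{equation}
and $\zeta_i/\zeta_{i+1}$ is not a root of unity.
\end{theorem}

This gives free discrete subgroups of $\SL(4,\R)$ with mixing singular flows (Example \ref{ex-pos}). In $\SL(3,\R)$, one element forces a topological form of the Howe--Moore conclusion.

\begin{corol}\label{cor-sl3}
For $G=\SL(3,\R)$ the following are equivalent.
\begin{itemize}
\item[(i)] Some element of $\G$ has an eigenvalue $\zeta$ such that $\zeta/\overline\zeta$ is not a root of unity.
\item[(ii)] The flow $\mathrm{diag}(e^t,e^t,e^{-2t})$ has a dense orbit in $\Omega_0$.
\item[(iii)] $\Omega_0=\G\backslash G$, and $\phi^t_\theta$ is topologically mixing of all orders for every $\theta\neq0$.
\end{itemize}
\end{corol}

We do not decide whether these conditions force $\G$ to be a lattice. Nor do we give an eigenvalue description of permeability beyond Theorem \ref{thm-sl}.

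\subsection{Key ideas}
Let $L$ be the centralizer of $\fa_J$. We regard $\G\backslash G$ as an $L$-extension of a hyperbolic system. Since $L$ may have a non-compact semisimple part, orbits can drift to infinity along the fibres.

\subsubsection*{Recurrence}
Permeability provides returns with bounded drift. Because $\G$ is a group, the drift of any return can then be undone up to a bounded error. A pigeonhole argument removes this error.

\subsubsection*{Decorrelation}
With recurrence in hand, paths along stable and unstable leaves can be approximated by orbits. We show that the holonomies of such paths generate a group whose closure is open in $L$. It follows that any two points of a compact subset of $\Omega_0$ are approximately joined in one and the same time.

\subsubsection*{Correcting Cartan projections}
The limit cone gives Cartan projections within $o(t)$ of $t\theta$. Decorrelation allows us to reduce this error by a fixed amount at each step until it is bounded, and then to make it arbitrarily small.

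\subsection{Organization of the paper}
Section 2 collects the results we quote. Section 3 deals with products of orbit segments. We compute the transitivity group in Section 4, and prove recurrence and decorrelation in Section 5. Theorem \ref{thm-main} is proved in Section 6. Section 7 treats $\SL(d,\R)$.

\subsection*{Relation to other works}
The transitivity group, and the principle that accessibility and recurrence give transitivity, are due to Brin \cite{Brin}. See \cite{MNT} for non-compact fibres. Versions of Proposition \ref{prop-H} with values in $AM$ or in $\exp\fa_J$ appear in \cite{GR}, \cite{Win} and \cite[Proposition 8.3]{KOW}. The pigeonhole step in Proposition \ref{prop-rec} is the one by which Gottschalk--Hedlund \cite{GH} show that a closed syndetic semigroup is a group. Lemmas \ref{lem-concat} and \ref{lem-closing} are standard shadowing and closing lemmas.

Dey--Hurtado \cite{DH} proved that $\Lambda=\cF$ for Zariski dense subgroups of $\SL(3,\mathbb Z)$ containing an infinite order element with a non-real eigenvalue; compare Corollary \ref{cor-sl3}. Other conditions under which $\Lambda$ is a union of fibres are given in \cite{DDT}.

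\section{Background}

\subsection{Parabolic subgroups}
We refer to \cite[Chapter VII]{Knapp}. Given $J\subset\Pi$, put $A_J=\exp\fa_J$, $\fa_J^+=\fa_J\cap\fa^+$ and $L=Z_G(A_J)$. Let $P=P_J=LU\supset MAN$ and $P^-=LU^-\supset MAN^-$ be the two opposite parabolic subgroups, with unipotent radicals $U$ and $U^-$. For $J=\emptyset$ we have $L=AM$ and $U=N$.

The product map $U^-\times L\times U\to G$ is an isomorphism onto a Zariski open set. We write $\ell(x)$ for the $L$-component of $x\in U^-LU$, so that $\ell(lxl')=l\,\ell(x)\,l'$ for $l,l'\in L$. The map $gL\mapsto(gP,gP^-)$ identifies $G/L$ with the open set of transverse pairs in $G/P\times G/P^-$. The points transverse to $gP^-$ form the Zariski open set $gU^-P$, and those transverse to $gP$ form $gUP^-$.

Let $L^\circ$ be the identity component of $L$, and $L'$ the connected subgroup with Lie algebra $[\fl,\fl]$. The group $L'$ is closed, normal in $L$, and has finite centre. We have $L=L'AM$ and $[M,M]\subset L'$, so $L/L'$ is a quotient of the abelian group $AM/[M,M]$. Moreover $AN\subset L^\circ U$, $AN^-\subset L^\circ U^-$, and $P\eta_0=L^\circ\eta_0=(K\cap L)\eta_0$.

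We give $\mathfrak g$ the scalar product defined by the Killing form $B$ and the Cartan involution. Let $O_\eps$ be the open ball of radius $\eps$ about the identity $e_G$ for the associated left invariant metric. For $v\in\fa^+$, the operator $\Ad(e^v)$ does not expand $\mathfrak n^-$, and $\Ad(e^{-v})$ does not expand $\mathfrak n$. We will also use the inequality
\begin{equation}\label{eq-cartan}
\|\mu(xgy)-\mu(g)\|\le\|\mu(x)\|+\|\mu(y)\|,
\end{equation}
the convergence $\mu(g^j)/j\to\lambda(g)$, and the fact that $v\mapsto\mu(e^v)$ is $1$-Lipschitz on $\fa$.

\subsection{Limit sets}
The following results are the only deep ones that we use.

\begin{theorem}\label{thm-known}
Let $\G<G$ be discrete and Zariski dense.
\begin{itemize}
\item[(i)] \emph{(Benoist \cite{Ben})} The set $\Lambda$ is the unique minimal closed $\G$-invariant subset of $\cF$, and it is Zariski dense. The pairs $(\g^+,\g^-)$ of loxodromic elements form a dense subset of $\Lambda\times\Lambda$. The cone $\cC(\G)$ is convex and is the asymptotic cone of $\mu(\G)$.
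\item[(ii)] \emph{(Dang--Glorieux \cite[Theorem 4.5]{DG})} $\G$ has a dense orbit in $\Lambda^{(2)}$.
\item[(iii)] \emph{(Guivarc'h--Raugi \cite[Theorem 2]{GR})} The preimage of $\Lambda$ in $G/AN$ is a finite disjoint union of minimal closed $\G$-invariant sets. The right action of $M$ permutes them transitively.
\item[(iv)] \emph{(Guivarc'h--Raugi \cite[Theorem 6.4]{GR})} The elements of $M\exp\fa^{++}$ which are conjugate to elements of $\G$ generate a subgroup of $AM/[M,M]$ whose closure has finite index.
\end{itemize}
\end{theorem}

Finitely many $\G$-translates of any non-empty open subset of $\Lambda$ cover $\Lambda$. Hence \emph{every non-empty open subset of $\Lambda$ is Zariski dense}. In particular $\Lambda^{(2)}$ is dense in $\Lambda\times\Lambda$ and has no isolated point.

Let $\cE\subset G$ be the preimage of one of the minimal sets in (iii). It is closed, and $\G gAN$ is dense in $\cE$ for every $g\in\cE$. We put $\tO_0=\cE\cap\tO_G$ and $\Omega_0=\G\backslash\tO_0$. The sets $\Omega_{[m]}=\Omega_0m$, for $m\in M$, are open and closed in $\Omega_G$.

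Let $\Lambda_J\subset G/P$ and $\Lambda_J^-\subset G/P^-$ be the images of $\Lambda$ under $g\eta_0\mapsto gP$ and $g\check\eta_0\mapsto gP^-$. Set
$$X=\{g\in G\mid gP\in\Lambda_J,\ gP^-\in\Lambda_J^-\}.$$
This set is closed, left $\G$-invariant and right $L$-invariant. It is the closure of $\tO_GL$, because $\Lambda^{(2)}$ is dense in $\Lambda\times\Lambda$.

\section{Products of orbit segments}

We first concatenate and close orbit segments. We then define the relation $\rs$, which records long segments in the directions of a face.

\subsection{Shadowing and closing}
For $g,h\in G$, $v\in\fa^+$ and $\eps>0$, write
$$g\xrightarrow{v,\eps}h\qquad\text{if}\qquad \G\cap gO_\eps e^vO_\eps h^{-1}\neq\emptyset .$$

\begin{lem}\label{lem-concat}
There is $c\ge1$ such that the following hold for all small $\eps$ and all $v,v'\in\fa^+$.
\begin{itemize}
\item[(i)] If $g\xrightarrow{v,\eps}h\xrightarrow{v',\eps}h'$, then $g\xrightarrow{v+v',c\eps}h'$.
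\item[(ii)] If $g\xrightarrow{v,\eps}h$, then $\G$ contains an element $gn^-ze^vnh^{-1}$, where $n^-\in N^-$, $z\in AM$ and $n\in N$ all lie in $O_{c\eps}$.
\item[(iii)] If in addition $g,h\in\tO_0$, there is $g'\in\tO_0\cap gO_{c\eps}$ with $g'e^v\in\G hO_{c\eps}$.
\end{itemize}
\end{lem}

\begin{proof}
Call an element small if its distance to $e_G$ is $O(\eps)$, uniformly in $v$ and $v'$. A small element is a product $n^-zn$ with small factors, and
$$e^v\,n^-zn\,e^{v'}=(e^vn^-e^{-v})z\;e^{v+v'}\;(e^{-v'}ne^{v'}).$$
The two conjugates are small, which gives (i). Applying this with $v'=0$, we can write any element of $O_\eps e^vO_\eps$ as $oe^vn$ with $o$ small and $n\in N$ small. Decomposing $o=n_1^-z_1n_1$ and moving $n_1$ across $e^v$ gives (ii).

For (iii), let $\g$ be the element in (ii) and put $g'=gn^-z$. Then $g'=\g hn^{-1}e^{-v}$ lies in $\cE$, and $g'\check\eta_0=g\check\eta_0\in\Lambda$. Hence $g'\in\tO_0$.
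\end{proof}

Thus, for $\theta\in\fa^+$, the flow $(\Omega_0,\phi^t_\theta)$ is topologically mixing if and only if for all $g,h\in\tO_0$ and $\eps>0$ we have $g\xrightarrow{t\theta,\eps}h$ for all large $t$.

\begin{lem}\label{lem-closing}
Let $J\neq\Pi$ and $\kappa<1$. Let $l_j\in L$ be such that $\Ad(l_j)|_{\fu^-}$ and $\Ad(l_j^{-1})|_{\fu}$ have norm at most $\kappa$, and let $g_j\to g$ and $h_j\to g$ in $G$. Then for large $j$,
$$g_jl_jh_j^{-1}=x_j\,l_jz_j\,x_j^{-1},\qquad\text{with } x_j\to g,\quad z_j\in L,\quad z_j\to e_G.$$
\end{lem}

\begin{proof}
Put $y_j=g_jl_jh_j^{-1}$ and use the chart $Y\mapsto\exp(Y)P$ of $G/P$. On the unit ball of $\fu^-$, the element $h_j^{-1}g_j$ tends to the identity in the $C^1$ topology, while $l_j$ is linear of norm at most $\kappa$. So $l_jh_j^{-1}g_j$ is a uniform contraction of this ball for large $j$, and its fixed point tends to $0$. Hence $y_j$ has a fixed point in $G/P$ which tends to $gP$. The same argument for $y_j^{-1}$ gives a fixed point in $G/P^-$ which tends to $gP^-$.

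We can write this pair of fixed points as $(x_jP,x_jP^-)$ with $x_j\to g$. Then $l_j'=x_j^{-1}y_jx_j$ lies in $P\cap P^-=L$. With $o_j=g_j^{-1}x_j$ and $o_j'=h_j^{-1}x_j$ we have $o_jl_j'=l_jo_j'$, hence $\ell(o_j)l_j'=l_j\ell(o_j')$. It remains to replace $x_j$ by $x_j\ell(o_j)^{-1}$.
\end{proof}

\begin{lem}\label{lem-Q}
There is a compact set $Q\subset\tO_0$ such that every $\g\in\G$ can be written $\g=ge^{\mu(\g)}h^{-1}$ with $g,h\in Q$.
\end{lem}

\begin{proof}
For every $x\in G$, the open cells $xN^-\eta_0$ and $xN\check\eta_0$ meet $\Lambda$. So there are $n^-\in N^-$ and $n\in N$ with $xn^-\eta_0\in\Lambda$ and $xn\check\eta_0\in\Lambda$. The same two points of $\Lambda$ serve for all elements near $x$. Hence $n^-$ and $n$ can be chosen bounded when $x$ is bounded.

Write $\g=k_1ak_2^{-1}$ with $k_1,k_2\in K$ and $a=e^{\mu(\g)}$. Choose a bounded $n^-\in N^-$ and $m\in M$ with $h_1=k_2n^-m\in\cE$. Then $g_1=\g h_1a^{-1}=k_1(an^-a^{-1})m$ is bounded and lies in $\cE$. Choose a bounded $n\in N$ with $g=g_1n\in\tO_0$. Then $h=\g^{-1}ga=h_1a^{-1}na$ is bounded and lies in $\tO_0$.
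\end{proof}

\subsection{Long segments along a face}
Fix $J\neq\Pi$ and a convex cone $\fc\subset\fa_J^+$. In the applications $\fc$ is either $\fa^+_J$ or a ray. We call $v\in\fa_J^+$ \emph{$T$-deep} if $\alpha(v)\ge T$ for all $\alpha\in\Pi\setminus J$.

\begin{defin}
Let $\bg=(g_i)$ and $\bh=(h_i)$ be in $G^r$. We write $\bg\rs\bh$ if for all $\eps,T>0$ there is a $T$-deep $v\in\fc$ such that $g_i\xrightarrow{v,\eps}h_i$ for every $i$. For $g\in G$ we put $S_g=\{l\in L\mid g\rs gl\}$.
\end{defin}

The time $v$ is required to be the same for all coordinates. The definition, and the next lemma, make sense for any subgroup of $G$ in place of $\G$.

\begin{lem}\label{lem-rel}
The relation $\rs$ is closed and transitive. It is unchanged when either side is multiplied on the left by an element of $\G^r$. Moreover:
\begin{itemize}
\item[(i)] If $\bg\rs\bh$, then $\bg\bl\bu\rs\bh\bl\bu^-$ for all $\bl\in L^r$, $\bu\in U^r$ and $\bu^-\in(U^-)^r$.
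\item[(ii)] $S_g$ is a closed subsemigroup of $L$, possibly empty. If $\fc=\fa_J^+$, then $S_gA_J=S_g$.
\end{itemize}
\end{lem}

\begin{proof}
Closedness and $\G$-invariance are clear, and transitivity follows from Lemma \ref{lem-concat}(i). The assertion about $\bl$ holds because $L$ commutes with $e^v$. For $u\in U$ we have
$$g\,oe^vo'\,h^{-1}=(gu)\,(u^{-1}ou)\,e^v\,(e^{-v}u^{-1}e^v)o'\,h^{-1},$$
and $e^{-v}u^{-1}e^v$ is close to $e_G$ when $v$ is deep. The case of $U^-$ is symmetric.

If $l,l'\in S_g$, then $g\rs gl\rs gl'l$, so $S_g$ is a semigroup. Finally, for $w\in\fa_J$ we have $e^vo'h^{-1}=e^{v+w}(e^{-w}o'e^w)(he^w)^{-1}$, and $v+w$ is deep when $v$ is deep enough.
\end{proof}

\begin{lem}\label{lem-axes}
Let $w\in\fa^{++}$ and $m\in M$. If $g\rs gme^{-w}$, then $(g\eta_0,g\check\eta_0)$ is a limit of pairs $(\g^+,\g^-)$, where $\g\in\G$ is loxodromic and $\alpha(\lambda(\g))\le\alpha(w)+1$ for all $\alpha\in J$.
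\end{lem}

\begin{proof}
The hypothesis gives elements $\g_j=g_j\,e^{v_j+w}m^{-1}\,h_j^{-1}$ of $\G$, with $v_j\in\fa_J^+$ and $g_j,h_j\to g$. Apply Lemma \ref{lem-closing} to the minimal parabolic subgroup. For large $j$, the element $\g_j$ is loxodromic, $(\g_j^+,\g_j^-)\to(g\eta_0,g\check\eta_0)$, and $\lambda(\g_j)-v_j\to w$.
\end{proof}

\section{The transitivity group}

In this section we show that the holonomies along $U$ and $U^-$ generate a group with open closure in $L$. The simple factors of $G$ contained in $L$ are treated first.

\subsection{Factors contained in $L$}
Let $\mathfrak g_J$ be the sum of the simple ideals of $\mathfrak g$ contained in $\fl$. These are the simple ideals whose simple roots all belong to $J$. Let $G_J$ be the adjoint group of $\mathfrak g_J$, and $\pi:G\to G_J$ the projection. It is trivial on $U$ and $U^-$.

\begin{lem}\label{lem-dense}
If $J$ is permeable, then $\pi(\G)$ is dense in $G_J$. In particular $J\ne\Pi$.
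\end{lem}

\begin{proof}
By Zariski density, the Lie algebra of $\overline{\pi(\G)}$ is an ideal. If it is proper, we divide by it and obtain a projection $\pi':G\to G'$ onto a non-trivial product of factors of $G_J$, such that $\pi'(\G)$ is discrete.

Take a non-empty relatively compact open subset of $\Lambda^{(2)}$. Consider the loxodromic $\g\in\G$ whose pair $(\g^+,\g^-)$ lies in it and which satisfy $\alpha(\lambda(\g))\le R$ for $\alpha\in J$. The elements $\pi'(\g)$ stay in a compact set, so there are finitely many of them. By permeability, a non-empty open subset of $\Lambda$ then has finite image in the Furstenberg boundary of $G'$. This contradicts its Zariski density.

Finally $J\neq\Pi$, because $\Ad(\G)$ is discrete.
\end{proof}

\subsection{Holonomies}
For $g,h\in X$, write $g\sim h$ if they are joined by a finite sequence of points \emph{of $X$}, each obtained from the previous one by left multiplication by an element of $\G$ or by right multiplication by an element of $U\cup U^-$. This equivalence relation is preserved by the right action of $L$. Hence
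$$H_g=\overline{\{l\in L\mid g\sim gl\}}$$
is a closed subgroup of $L$. We have $H_{gl}=l^{-1}H_gl$, and $H_g=H_h$ when $g\sim h$. Moreover,
\begin{equation}\label{eq-access}
\text{for all } g,h\in X\text{ there is } l\in L \text{ with } g\sim hl.
\end{equation}
Indeed, $\Lambda_J$ contains a point $gu_1^-P=hu_2^-P$ transverse to both $gP^-$ and $hP^-$. Then $gu_1^-u=hu_2^-l$ for some $u\in U$ and $l\in L$, and $g\sim gu_1^-\sim hu_2^-l\sim hl$. In particular the groups $H_g$ are all conjugate in $L$.

\begin{prop}\label{prop-H}
If $J$ is permeable, then $H_g\supset L^\circ$ for every $g\in X$.
\end{prop}

\begin{proof}
After conjugating $\G$ we may assume $g=e_G$. Write $H=H_{e_G}$, with Lie algebra $\mathfrak h$.

\textbf{Step 1: two families of elements of $H$.}
If $\g=u^-lu\in\G\cap U^-LU$, then $u^-\in X$ and
$$e_G\sim u^-\sim u^-(lul^{-1})=\g l^{-1}\sim l^{-1}.$$
So $\ell(\g)\in H$. It follows that $H$ is Zariski dense in $L$, and that $\mathfrak h$ is an ideal of $\fl$.

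Next let $u\in U\cap X$ and $u^-\in U^-\cap X$, and suppose that $u^{-1}u^-=u_1^-lu_1\in U^-LU$. The point $uu_1^-=u^-u_1^{-1}l^{-1}$ projects to $(u^-P,uP^-)$, so it lies in $X$. Hence
$$e_G\sim u\sim uu_1^-\sim u^-l^{-1}\sim l^{-1},$$
and $\ell(u^{-1}u^-)\in H$.

\textbf{Step 2: a simple ideal $\fs$ of $\fl$ with $\fs\not\subset\mathfrak h$ lies in $\mathfrak g_J$.}
We have $[\mathfrak h,\fs]\subset\mathfrak h\cap\fs=0$, so the identity component of $H$ centralizes $\fs$. By Step 1,
\begin{equation}\label{eq-central}
\Ad\big(\ell(u^{-1}u^-)\big)|_{\fs}=\mathrm{id}
\end{equation}
for all $u\in U\cap X$ and $u^-\in U^-\cap X$ close enough to $e_G$. These elements parametrize neighbourhoods of $P^-$ in $\Lambda_J^-$ and of $P$ in $\Lambda_J$. They are therefore Zariski dense in $U$ and $U^-$, and \eqref{eq-central} holds wherever it is defined.

Let $\mathrm{pr}$ be the projection of $\mathfrak g=\fu^-\oplus\fl\oplus\fu$ onto $\fl$. For $Y\in\fu$ and $Z\in\fu^-$,
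$$\frac{d}{dt}\Big|_{t=0}\ell(e^{sY}e^{tZ})=\mathrm{pr}\big(\Ad(e^{sY})Z\big).$$
Differentiating in $s$, we find that $\mathrm{pr}[Y,Z]$ centralizes $\fs$. As $\fs=[\fs,\fs]$, its centralizer is $B$-orthogonal to it. So for $V\in\fs$,
$$B([V,Y],Z)=B(V,[Y,Z])=B(V,\mathrm{pr}[Y,Z])=0 .$$
The form $B$ pairs $\fu$ and $\fu^-$ perfectly, so $[\fs,\fu]=0$, and likewise $[\fs,\fu^-]=0$. Thus $\fs$ is an ideal of $\mathfrak g$.

\textbf{Step 3: $H\supset L'$.}
Write $[\fl,\fl]=\fl_1\oplus\mathfrak g_J$ as a sum of ideals. By Step 2, $H$ contains the connected subgroup $L_1$ with Lie algebra $\fl_1$.

The set $\G\cap U^-LU$ generates $\G$: given $\g$, Zariski density provides $f\in\G$ with both $f$ and $\g f$ in $U^-LU$. Since $\pi(\ell(\g))=\pi(\g)$, we get $\pi(H)\supset\pi(\G)$, which is dense by Lemma \ref{lem-dense}. The group $H\cap L'$ contains $[H,H]$ and $G_J$ is perfect, so $\pi(H\cap L')$ is dense as well. It is also closed, because $L'/L_1\to G_J$ is a finite covering. Hence $H\cap L'$ is a closed subgroup of finite index of the connected group $L'$, and $H\supset L'$.

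\textbf{Step 4: the abelian quotient.}
The groups $H_h$, $h\in X$, are conjugate to $H$, and $L/L'$ is abelian. So they are all equal to $H$. If $\g\in\G$ and $h^{-1}\g h=z\in M\exp\fa^{++}$, then $h\in\tO_G$ and $h\sim\g h=hz$. Thus $z\in H$. By Theorem \ref{thm-known}(iv), $H/L'$ has finite index in $L/L'$. Being closed, $H$ contains $L^\circ$.
\end{proof}

\section{Decorrelation}

We first show that recurrence implies decorrelation, and then that permeability implies recurrence.

\subsection{From recurrence to decorrelation}

\begin{prop}\label{prop-decor}
Let $J$ be permeable and let $\fc\subset\fa_J^+$ be a convex cone. Assume that $g\rs g$ for every $g\in\tO_G$. Then:
\begin{itemize}
\item[(i)] $g\rs gl$ for all $g\in X$ and $l\in L^\circ$.
\item[(ii)] For every compact $Q'\subset\tO_0$ and all $\eps,T>0$, there is a $T$-deep $v\in\fc$ such that $g\xrightarrow{v,\eps}h$ for all $g,h\in Q'$.
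\item[(iii)] $\Lambda$ is a union of fibres of $\cF\to G/P$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the following two statements.
\begin{itemize}
\item[$(R_r)$] $\bg\rs\bg$ for every $\bg\in X^r$.
\item[$(A_r)$] $\bg\rs\bh$ whenever $\bg,\bh\in X^r$ and $g_i\sim h_i$ for all $i$.
\end{itemize}
Statement $(R_1)$ follows from the hypothesis and Lemma \ref{lem-rel}, since $X=\overline{\tO_GL}$.

Next, $(R_r)$ implies $(A_r)$. By transitivity it suffices to treat a single move. If $\bh=\bg\bu$ with $\bu\in U^r$, then $\bh\rs\bh$ gives $\bg=\bh\bu^{-1}\rs\bh$. If $\bh=\bg\bu^-$ with $\bu^-\in(U^-)^r$, then $\bg\rs\bg$ gives $\bg\rs\bh$. Moves by $\G$ have no effect.

Finally, $(A_1)$ implies $(R_r)$. By Lemma \ref{lem-rel}(i) we may multiply each $g_i$ by an element of $L$, so by \eqref{eq-access} we may assume that all the $g_i$ are equivalent. Then $g_1\rs g_2\rs\cdots\rs g_r\rs g_1$. Given $\eps$ and $T$, choose $T$-deep times $v_1,\dots,v_r\in\fc$ for these $r$ arrows. Going once around the cycle from $g_i$, Lemma \ref{lem-concat}(i) gives $g_i\xrightarrow{v,c^r\eps}g_i$ with $v=v_1+\dots+v_r$. This time does not depend on $i$.

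So $(A_r)$ holds for every $r$. Since $\rs$ is closed, Proposition \ref{prop-H} gives
\begin{equation}\label{eq-tuple}
\bh\rs\bh\bl\quad\text{and}\quad\bh\bl\rs\bh\qquad\text{for all }\bh\in X^r,\ \bl\in(L^\circ)^r .
\end{equation}
This contains (i).

For (ii), fix $\bh\in\tO_0^{\,r}$ and let $E=\{\bg\in G^r\mid\bg\rs\bh\}$. This set is closed, left $\G^r$-invariant, and contains $\bh$. It is right invariant under $(L^\circ U)^r$, because $\bg\rs\bh$ implies $\bg\bl\bu\rs\bh\bl\rs\bh$. As $AN\subset L^\circ U$, minimality of $\cE$ gives $E\supset\cE^r$. Hence $\bg\rs\bh$ for all $\bg,\bh\in\tO_0^{\,r}$. Apply this, with $\eps/2$, to the list of all pairs of points of a finite $\eps/2$-dense subset of $Q'$.

For (iii), let $g\in\tO_G$ and $l\in L^\circ$. Since $gl\rs g$, Lemma \ref{lem-concat}(ii) gives $\g_j\in\G$ and $n_j^-\to e_G$ with $\g_jg\eta_0=gln_j^-\eta_0$. So $gl\eta_0\in\Lambda$, and $\Lambda$ contains the fibre $gL^\circ\eta_0$. Every point of $\Lambda$ is of the form $g\eta_0$ with $g\in\tO_G$.
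\end{proof}

\subsection{From permeability to recurrence}

\begin{prop}\label{prop-rec}
Let $J$ be permeable and $\fc=\fa_J^+$. Then $g\rs g$ for every $g\in\tO_G$.
\end{prop}

\begin{proof}
In Steps 1 to 4 we assume that $J$ is maximal among permeable sets. Let $R$ be as in Definition \ref{def-perm}.

\textbf{Step 1: bounded returns.} \emph{There is a compact $D\subset AM$ such that every $x\in\tO_G$ satisfies $x\rs xd$ for some $d\in D$.}

Let $\beta\notin J$ and $T>0$. Consider the closure in $\Lambda^{(2)}$ of the pairs $(\g^+,\g^-)$ with $\alpha(\lambda(\g))\le R$ for $\alpha\in J$ and $\beta(\lambda(\g))\le T$. It is $\G$-invariant, and it is proper by maximality. By Theorem \ref{thm-known}(ii) it is nowhere dense.

So for every $x\in\tO_G$ there are $\g_j=x_jm_je^{\lambda_j}x_j^{-1}\in\G$, with $x_j\to x$, $m_j\in M$ and $\lambda_j\in\fa^{++}$, such that $\alpha(\lambda_j)\le R$ for $\alpha\in J$ and $\beta(\lambda_j)\to\infty$ for $\beta\notin J$. Write $\lambda_j=v_j+w_j$, where $v_j\in\fa_J^+$ and the simple roots outside $J$ vanish on $w_j$. The norm of $w_j$ is bounded in terms of $R$ only. If $d$ is a limit point of $(m_je^{w_j})^{-1}$, then $x\rs xd$.

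From now on we fix $g\in\tO_G$.

\textbf{Step 2.} \emph{There is a compact $D'\subset L$ such that every $x\in gO_1$ with $xP\in\Lambda_J$ satisfies $x\rs gd'$ for some $d'\in D'$.}

By minimality and compactness of $\Lambda$, there are a finite set $F\subset\G$ and a compact set $C^-\subset N^-$ such that every point of $\Lambda$ is sent into $gC^-\eta_0$ by some element of $F$. Given $x$, choose $k\in K\cap L$ with $xk\eta_0\in\Lambda$. Then for some $f\in F$,
$$fxk=gn^-p,\qquad n^-\in C^-,\quad p\in MAN .$$
Here $p$ is bounded independently of $x$, and $gn^-\in\tO_G$. By Step 1, $gn^-\rs gn^-d$ with $d\in D$.

Write $p=lu$ with $l\in L$ and $u\in U$, and write $n^-dl=l'u^-$ with $l'\in L$ and $u^-\in U^-$. The element $l'$ is bounded. Lemma \ref{lem-rel} gives successively $fxk\rs gl'u^-$, then $xk\rs gl'$, then $x\rs gl'k^{-1}$.

\textbf{Step 3: undoing the drift.} \emph{For every $s\in S_g$ there is $d'\in D'$ with $d's^{-1}\in S_g$.}

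Since $g\rs gs$, there is $\g\in\G$ with $\g g=g\,oe^vo's^{-1}$, where $v\in\fa_J^+$ and $o,o'$ are as close to $e_G$ as we wish. Decompose $o'=u^-lu$. Then
$$\g g=x\,e^vs^{-1}u',\qquad x=g\,o\,(e^vu^-e^{-v})\,l,\quad u'\in U .$$
We may assume that $x\in gO_1$, and we have $xP=\g gP\in\Lambda_J$. By Step 2, $x\rs gd'$ with $d'\in D'$. Lemma \ref{lem-rel}(i) gives $\g g\rs gd'e^vs^{-1}$, so $d's^{-1}e^v\in S_g$. We conclude with Lemma \ref{lem-rel}(ii).

\textbf{Step 4: pigeonhole.}
By Step 1, $S_g$ contains some element $d_0$. Given $d_j\in S_g$, Step 3 provides $d_{j+1}\in D'$ with $d_{j+1}d_j^{-1}\in S_g$, and then $d_{j+1}\in S_g$ too. Hence $d_jd_i^{-1}\in S_g$ for all $j>i$. As $D'$ is compact and $S_g$ is closed, $e_G\in S_g$. This is the assertion for maximal $J$.

\textbf{Step 5: the general case.}
Let $J'\supset J$ be a maximal permeable set. Given $\eps$ and $T$, choose a $T$-deep $w\in\fa_J^+$. By Steps 1 to 4 and Proposition \ref{prop-decor}(i) for $J'$, for every $\eps'>0$ there is $v\in\fa_{J'}^+$ such that $\G$ meets $gO_{\eps'}e^vO_{\eps'}e^wg^{-1}$. For $\eps'$ small enough this gives $g\xrightarrow{v+w,\eps}g$. The vector $v+w$ lies in $\fa_J^+$ and is $T$-deep.
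\end{proof}

\section{Conditions for topological mixing}

Both implications of Theorem \ref{thm-main} rest on one lemma about Cartan projections.

\subsection{Correcting Cartan projections}
For $p\in\fa^+$, let $\rho(p)$ be the distance from $p$ to the discrete set $\mu(\G)$.

\begin{lem}\label{lem-steer}
Assume that the conclusion of Proposition \ref{prop-decor}(ii) holds for $J$ and $\fc$. Then there are $C>0$ and a $1$-deep $v_0\in\fc$ such that
\begin{equation}\label{eq-steer}
\rho(p')\le\max\big(C,\rho(p)-1\big)\qquad\text{for all }p,p'\in\fa^+\text{ with }\|p'-p-v_0\|\le1 .
\end{equation}
Moreover $\cC(\G)$ contains every $q\in\fa^+$ with $\|q-v_0\|\le1$.
\end{lem}

\begin{proof}
Let $Q$ be given by Lemma \ref{lem-Q}, and fix $h_0\in Q$. By \eqref{eq-cartan} there is $C$ such that $\|\mu(xay^{-1})-\mu(a)\|\le C$ for all $x,y\in QO_1$ and $a\in A$. Let $W$ be the closed ball of radius $C+2$ about $0$ in $\fa$. Choose a small $\eps$ with $e^{-w}O_{c\eps}e^w\subset O_1$ for all $w\in W$. Let $v_0$ be the time given by Proposition \ref{prop-decor}(ii) for the compact set $Q\cup h_0\exp W$, for this $\eps$ and for $T=1$.

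Take $\g\in\G$ with $\|\mu(\g)-p\|=\rho(p)$, and write $\g=ge^{\mu(\g)}h^{-1}$ with $g,h\in Q$. For every $w\in W$ we have
$$g\xrightarrow{\mu(\g),\eps}h\xrightarrow{v_0,\eps}h_0e^{-w}.$$
By Lemma \ref{lem-concat}(i), $\G$ contains an element $\g'$ of $gO_1e^{\mu(\g)+v_0+w}O_1h_0^{-1}$. Since $\|\mu(\g)+v_0-p'\|\le\rho(p)+1$, we can choose $w\in W$ so that
$$\|\mu(\g)+v_0+w-p'\|\le\max\big(0,\rho(p)-C-1\big).$$
The map $v\mapsto\mu(e^v)$ is $1$-Lipschitz and fixes $p'$. Hence $\|\mu(\g')-p'\|\le C+\max(0,\rho(p)-C-1)$, which is \eqref{eq-steer}.

Now let $q\in\fa^+$ with $\|q-v_0\|\le1$. Starting from $\rho(0)=0$, we obtain $\rho(jq)\le C$ for all $j\ge0$. So $q$ lies in the asymptotic cone of $\mu(\G)$, which is $\cC(\G)$.
\end{proof}

If $J$ is permeable, Propositions \ref{prop-rec} and \ref{prop-decor} apply with $\fc=\fa_J^+$. Lemma \ref{lem-steer} then shows that (d) holds for all $\theta\in\fa_J$ near $v_0$. Together with Proposition \ref{prop-decor}(iii), this proves the last assertion of Theorem \ref{thm-main}.

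\subsection{Necessary condition}
Let $\theta=\Ad(\omega)\theta^+$ as in Theorem \ref{thm-main}, and suppose that $(\Omega_0,\phi^t_\theta)$ has a dense orbit. We show that $\tO_G\,\omega=\tO_G$ and that $\theta^+$ satisfies (e). For $\omega=e_G$ this is the implication (a)$\Rightarrow$(e).

Open subsets of $\tO_0$ project to open subsets of $\Lambda^{(2)}$, which has no isolated point. So compact pieces of orbits are nowhere dense in $\Omega_0$. It follows that $\theta\ne0$, and that $\Omega_0$ is the union of the forward and backward limit sets of the dense orbit. One of these two closed invariant sets contains the orbit, and so equals $\Omega_0$. In either case, any non-empty open set is joined to any other by arbitrarily long forward orbit segments.

Right multiplication by $\omega$ conjugates $(\Omega_0,\phi_\theta^t)$ to $(\Omega_0\omega,\phi^t_{\theta^+})$. Let $J$ be the set of simple roots vanishing on $\theta^+$, and let $\fc=\R_+\theta^+$. We have just shown that
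$$g\rs h\qquad\text{for all }g,h\in\tO_0\,\omega .$$
Fix $w\in\fa^{++}$. The set $\tO_0\,\omega$ is $A$-invariant, so Lemma \ref{lem-axes} applies to each of its points. In particular $\tO_0\,\omega\subset\tO_G$, and hence $\tO_G\,\omega=\tO_0\,\omega M\subset\tO_G$. A power of $\omega$ lies in $M$, so this inclusion is an equality.

Every pair in $\Lambda^{(2)}$ is therefore of the form $(g\eta_0,g\check\eta_0)$ with $g\in\tO_0\,\omega$, and Lemma \ref{lem-axes} shows that $J$ is permeable. Also $g\rs g$ for all $g\in\tO_0\,\omega M=\tO_G$. Thus Proposition \ref{prop-decor} and Lemma \ref{lem-steer} apply to the ray $\fc$. The vector $v_0$ is a positive multiple of $\theta^+$, so $\cC(\G)$ contains a neighbourhood of $\theta^+$ in $\fa^+$.

\subsection{Sufficient condition}
Let $\theta\in\fa^+$. The implications (e)$\Rightarrow$(d) and (c)$\Rightarrow$(b) are clear, and (b)$\Rightarrow$(a) follows from Baire's theorem.

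\begin{proof}[Proof of (d)$\Rightarrow$(b)]
By Proposition \ref{prop-rec}, both Proposition \ref{prop-decor} and Lemma \ref{lem-steer} apply with $\fc=\fa_J^+$. Let $C$ and $v_0$ be given by the latter.

\textbf{Step 1.} \emph{For every $v\in\fa_J$, we have $\rho(t\theta-v)\le C$ for all large $t$.}

By (d), we can choose $\delta>0$ such that $\theta'=\theta-\delta v_0$ lies in $\cC(\G)$ and $\alpha(\theta')>0$ for $\alpha\notin J$. The direction $\theta'$ is a limit of directions of vectors $\lambda(\g)$, and $\mu(\g^j)/j\to\lambda(\g)$. Therefore $\rho(t\theta')=o(t)$.

Put $k=\lfloor\delta t\rfloor$ and $p=t\theta-v-kv_0$. Then $p=t\theta'+O(1)$, so $p\in\fa_J^+$ for large $t$, and $\rho(p)=o(t)$. Applying \eqref{eq-steer} along $p,\,p+v_0,\dots,p+kv_0$ gives
$$\rho(t\theta-v)\le\max\big(C,\rho(p)-k\big),$$
and the right side equals $C$ for large $t$.

\textbf{Step 2.}
Let $g,h\in\tO_0$ and let $\eps$ be small. With $Q$ as in Lemma \ref{lem-Q}, put
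$$Q'=\{g,h\}\cup\{xe^w\mid x\in Q,\ w\in\fa,\ \|w\|\le C\}.$$
Let $v_1\in\fa_J^+$ be a time given by Proposition \ref{prop-decor}(ii) for $Q'$ and $\eps$. By Step 1 and Lemma \ref{lem-Q}, for every large $t$ there are $x,y\in Q'$ with $xe^{t\theta-2v_1}y^{-1}\in\G$. Hence
$$g\xrightarrow{v_1,\eps}x\xrightarrow{t\theta-2v_1,\eps}y\xrightarrow{v_1,\eps}h .$$
Lemma \ref{lem-concat}(i) gives $g\xrightarrow{t\theta,c^2\eps}h$ for all large $t$, and Lemma \ref{lem-concat}(iii) gives (b).
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(c)]
Let $x,y\in\tO_0$ with $y\in xO_\eps$, and write $y=xn^-zn$. The point $x'=xn^-z=yn^{-1}$ lies in $\cE$ and satisfies $x'\check\eta_0=x\check\eta_0$, so $x'\in\tO_0$. For all $t\ge0$, the point $x'e^{-t\theta}$ is $O(\eps)$-close to $xe^{-t\theta}$, and $x'e^{t\theta}$ is $O(\eps)$-close to $ye^{t\theta}$. Thus two orbit segments of $\Omega_0$ which almost meet are shadowed by a single one, with an error independent of their lengths.

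Choose $x_i\in V_i$ for $0\le i\le r$. By (b), for all large $t_i$ there is a segment of length $t_i$ from the $\eps$-ball about $x_{i-1}$ to the $\eps$-ball about $x_i$. Joining these $r$ segments, with $\eps$ small enough, gives (c).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-main}]
Let $\theta=\Ad(\omega)\theta^+$, where $\tO_G\,\omega=\tO_G$ and $\theta^+$ satisfies (d). Then $\phi^t_{\theta^+}$ is mixing of all orders on every $\Omega_{[m]}$. In particular no $\Omega_{[m]}$ has a non-empty proper subset which is open, closed and $A$-invariant.

Multiplication by $\omega$ is a homeomorphism of $\Omega_G$ which normalizes $A$. It therefore permutes the sets $\Omega_{[m]}$. So $(\Omega_0,\phi^t_\theta)$ is conjugate to some $(\Omega_{[m]},\phi^t_{\theta^+})$, and satisfies (c). The converse was proved in \S6.2.
\end{proof}

\section{The special linear group}

We show that permeability can be checked at one point, and deduce Theorem \ref{thm-sl}. In this section $\fc=\fa_J^+$.

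\subsection{A criterion at one point}
The next two lemmas hold for any $G$ and any $J\ne\Pi$.

\begin{lem}\label{lem-one}
If $S_g\supset L^\circ$ for some $g\in G$, then $J$ is permeable.
\end{lem}

\begin{proof}
The sets $E^+=\{x\mid x\rs g\}$ and $E^-=\{y\mid g\rs y\}$ are closed, left $\G$-invariant, and contain $g$. By Lemma \ref{lem-rel}(i) and the hypothesis, $E^+$ is right $AN$-invariant and $E^-$ is right $AN^-$-invariant. So $E^+\eta_0$ and $E^-\check\eta_0$ are closed $\G$-invariant subsets of $\cF$, and both contain $\Lambda$.

Fix $w\in\fa^{++}$. For every $h\in\tO_G$ there are thus $m,m'\in M$ with $hm\rs g\rs hm'e^{-w}$. Now apply Lemma \ref{lem-axes} to $hm$.
\end{proof}

\begin{lem}\label{lem-levi}
Let $\G'$ be any subgroup of $G$, and define $\rs$ and $S_g$ using $\G'$. If $g\rs g$, then $\ell(g^{-1}fg)^{-1}\in S_g$ for every $f\in\G'\cap gU^-LUg^{-1}$.
\end{lem}

\begin{proof}
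Write $g^{-1}fg=u^-lu$. Then $gu^-=fgl^{-1}u'$ with $u'\in U$. Lemma \ref{lem-rel} gives $g\rs gu^-$, hence $g\rs gl^{-1}u'$. It also gives $gl^{-1}u'\rs gl^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-sl}}
Here $J=\{\alpha_i\}$. The group $L$ consists of block diagonal matrices with a single $2\times2$ block. We have $L'=\SL(2,\R)$ and $L^\circ=A_JL'$, and $L^\circ$ contains the square of every element of $L$.

Suppose that $\g\in\G$ has the stated properties. Then $\g^2=ge^vkg^{-1}$, where $v\in\fa_J$ is positive on $\Pi\setminus J$ and $k\in\SO(2)\subset L'$ has infinite order. The powers of $\g^2$ show that $S_g\supset\SO(2)$, and in particular that $g\rs g$.

By Zariski density there is $f\in\G$ such that the $2\times2$ block of $\ell(g^{-1}fg)^2$ is not a similarity. By Lemmas \ref{lem-levi} and \ref{lem-rel}(ii), $S_g$ contains some $s\in L'\setminus\SO(2)$. In $\SL(2,\R)$ we have $s^{-1}\in\SO(2)\,s\,\SO(2)$. So $S_g$ contains the closed group generated by $\SO(2)$ and $s$, which is $L'$. By Lemma \ref{lem-one}, $J$ is permeable.

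For the converse we use the following consequence of Lemma \ref{lem-closing}, valid for any subgroup $\G'$ of $G$.
\begin{itemize}
\item[$(\dagger)$] If $S_g\supset L'$ for the group $\G'$, then $\G'$ contains elements satisfying \eqref{eq-type}, and their ratios $\zeta_i/\zeta_{i+1}$ take infinitely many values.
\end{itemize}
Indeed, let $l\in L'$ be a rotation of angle $\varphi\in(0,\pi)$. Since $g\rs gl^{-1}$, the group $\G'$ contains conjugates of elements $e^{v_j}lz_j$, where $v_j\in\fa^+_J$ is arbitrarily deep and $z_j\to e_G$ in $L$. For large $j$ they satisfy \eqref{eq-type}, and their ratios tend to $e^{\pm2\sqrt{-1}\varphi}$.

Now assume that $J$ is permeable. By Propositions \ref{prop-rec} and \ref{prop-decor}(i), $S_g\supset L'$ for all $g\in X$. By $(\dagger)$, some element of $\G$ satisfies \eqref{eq-type}. If its ratio is not a root of unity, we are done. Otherwise one of its powers is $a=ge^vg^{-1}$, with $v\in\fa_J$ positive on $\Pi\setminus J$. The point $gP$ attracts under $a$ every point transverse to $gP^-$, so it lies in $\Lambda_J$. Likewise $gP^-\in\Lambda_J^-$. Thus $g\in X$.

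For every $l\in L'$ we have $g\rs gl^{-1}$, so $g^{-1}\G g$ contains elements $oe^{v'}o'l$ with $v'\in\fa_J^+$ and $o,o'$ arbitrarily close to $e_G$. Their images under $\ell$ have the form $se^{v''}$, with $v''\in\fa_J$ and $s\in L'$ arbitrarily close to $l$. We can therefore choose $f_1,f_2\in\G$ with $\ell(g^{-1}f_jg)\in s_jA_J$, where $s_1,s_2\in\SL(2,\R)$ are elliptic, close to the identity, and have distinct fixed points in the hyperbolic plane.

The closed semigroup generated by $s_1^{-1}$ and $s_2^{-1}$ is a group, since both are elliptic. It is non-elementary, and it is not discrete by J{\o}rgensen's inequality \cite{Jor}. Hence it is $\SL(2,\R)$.

Let $\G'=\langle a,f_1,f_2\rangle$. The powers of $a$ give $g\rs g$ for $\G'$, so Lemma \ref{lem-levi} gives $S_g\supset L'$ for $\G'$. The infinitely many ratios provided by $(\dagger)$ have degree at most $d^2$ over the finitely generated field of matrix entries of $\G'$. Only finitely many roots of unity have this property. So one of these ratios is not a root of unity. \qed

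\subsection{Proof of Corollary \ref{cor-sl3}}
The implication (iii)$\Rightarrow$(ii) is clear, and (ii)$\Rightarrow$(i) follows from Theorems \ref{thm-main} and \ref{thm-sl}.

Assume (i), for an element $\g$. Discreteness forces $|\zeta|\ne1$. By Theorem \ref{thm-sl} applied to $\g$ and $\g^{-1}$, both $\{\alpha_1\}$ and $\{\alpha_2\}$ are permeable. The vectors $\lambda(\g)$ and $\lambda(\g^{-1})$ span the two walls, so $\cC(\G)=\fa^+$ by convexity.

The set $\Lambda$ is a union of fibres for both projections of $\cF$, to the projective plane and to its dual. Any two flags are joined by a chain of such fibres, so $\Lambda=\cF$. Then $\tO_G=G$ is connected and equals $\tO_0$. Theorem \ref{thm-main} now gives (iii). \qed

\subsection{Examples}

\begin{example}\label{ex-pos}
Let $G=\SL(4,\R)$, $J=\{\alpha_2\}$ and $\theta=(1,0,0,-1)$. If $J$ is permeable, the convex cone $\cC(\G)\cap\fa_J$ has non-empty interior in the plane $\fa_J$. It is invariant under the opposition involution, whose fixed line in $\fa_J$ is $\R\theta$. So $\theta$ is an interior point.

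Consequently, the flow $\mathrm{diag}(e^t,1,1,e^{-t})$ is topologically mixing on $\Omega_0$ if and only if some element of $\G$ has eigenvalues $|\zeta_1|>|\zeta_2|=|\zeta_3|>|\zeta_4|$ with $\zeta_3=\overline{\zeta_2}$ and $\zeta_2/\zeta_3$ not a root of unity. Such a matrix and its inverse are proximal on projective space. By the usual ping-pong argument, a large power of it belongs to a Zariski dense, free, discrete subgroup.
\end{example}

\begin{example}\label{ex-neg}
Let $G=\SL(3,\R)$ and $a=\mathrm{diag}(2,2,1/4)$. In the projective plane, $a$ fixes the point $p=[e_3]$ and every point of the line $D=\mathbb P\langle e_1,e_2\rangle$. Let $b$ be a loxodromic element whose powers are Zariski dense in a maximal torus, with eigenvectors in general position.

Let $Y_b$ be a small compact neighbourhood of the attracting and repelling points of $b$. Let $Y_a$ be a small compact neighbourhood of the union of $p$ and of the projection of $Y_b$ from $p$ to $D$. Then $Y_b$ avoids $Y_a\cup D$, and $Y_a$ avoids the repelling lines of $b$ and $b^{-1}$. For large $q$ and all $j\neq0$, the element $a^{qj}$ sends $Y_b$ into a fixed compact subset of the interior of $Y_a$, and $b^{qj}$ sends $Y_a$ into a fixed compact subset of the interior of $Y_b$. So $\G=\langle a^q,b^q\rangle$ is free and discrete.

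The Lie algebra of its Zariski closure is invariant under the torus of $b$. It contains $\log a$, which has no zero entry in the eigenbasis of $b$. Hence $\G$ is Zariski dense.

Since $\lambda(a)$ and $\lambda(a^{-1})$ span the two walls, $\cC(\G)=\fa^+$. On the other hand, the orbit of the attracting point of $b$ stays in $Y_a\cup Y_b$, so $\Lambda\neq\cF$. By Corollary \ref{cor-sl3}, the flow $\mathrm{diag}(e^t,e^t,e^{-2t})$ has no dense orbit in $\Omega_0$.
\end{example}

\end{document}
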